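\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\cc{{\bf C}}
\def\hh{{\bf H}}
\def\calc{\mathcal{C}}
\def\cala{\mathcal{A}}
\def\calf{\mathcal{F}}
\def\caln{\mathcal{N}}
\def\calu{\mathcal{U}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator*{\LIM}{LIM}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Torsion and Volume Rigidity in Classical Knot Concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the hyperbolic knots whose commutator subgroup is residually torsion--free nilpotent and whose Alexander polynomial is irreducible, has degree twice the genus, and satisfies an explicit genericity condition. The only relations among these knots in the topological concordance group are $K\#-K=0$. Hence the subgroup they generate has no torsion of order greater than two, and all of its torsion comes from amphicheirality. Each of these knots is the unique hyperbolic knot of least volume in its concordance class. The knots need not be fibered, and the concordances need not be ribbon.
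\end{abstract}

\maketitle

\section{Introduction}

Let $\calc$ be the group of topological, locally flat concordance classes of oriented knots in $S^3$. It maps onto Levine's algebraic concordance group $\zz^\infty\oplus\zz_2^\infty\oplus\zz_4^\infty$ \cite{le}. The inverse of a knot $K$ is its reversed mirror image $-K$, and the only known source of torsion in $\calc$ is negative amphicheirality, $K=-K$. It is conjectured that there is no torsion of order greater than two, and Gordon asked whether every class of order two contains a negative amphicheiral knot; see \cite[Problems 1.32 and 1.94]{k}.

Livingston and Naik approached these questions through the Casson--Gordon invariants of the 2--fold branched cover $M_K$.

\begin{theorem}[\cite{ln2, ln3}]
If the $p$--primary part of $H_1(M_K)$ is $\zz_{p^k}$, with $p\equiv 3 \bmod 4$ and $k$ odd, then $K$ has infinite order. If the $3$--primary part is $\zz_3\oplus\zz_{3^{2i}}$, then $K$ does not have order four.
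\end{theorem}

All concordance relations are known in some special families, such as the twisted doubles of the unknot \cite{kim} and, in the smooth category, the two--bridge knots \cite{lisca}. For fibered knots there are general results under a ribbon hypothesis. Building on \cite{cg}, Miyazaki \cite{mi} showed that if a sum of prime fibered knots with irreducible Alexander polynomials is ribbon, then the summands cancel in pairs. Agol and Ren \cite{ar} showed that simplicial volume is monotone under ribbon concordance of fibered knots. They also showed that the slice--ribbon and smooth Poincar\'e conjectures together would exclude fibered knots of finite order greater than two.

We prove statements of this kind with neither a ribbon nor a fibering hypothesis. Call a polynomial {\it nonresonant} if no quotient of two distinct roots of it is a root of a polynomial $f\in\zz[t]$ with $f(1)=1$. Call a knot $K$ {\it admissible} if
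\begin{enumerate}
\item $K$ is hyperbolic;
\item the Alexander polynomial $\Delta_K$ has degree twice the genus of $K$, and the commutator subgroup of the knot group is residually torsion--free nilpotent;
\item $\Delta_K$ is irreducible and nonresonant.
\end{enumerate}
Condition (2) holds for fibered knots, for two--bridge knots, and for alternating knots whose Alexander polynomial has prime power leading coefficient \cite{mm, jo}. It is conjectured to hold for all alternating knots \cite{jo}. Nonresonance holds for every quadratic Alexander polynomial, and Section \ref{apps} gives simple criteria in higher degree.

\begin{theorem}\label{main}
Let $K_1,\dots,K_r$ be admissible knots with Alexander polynomial $\Delta$, and let $J$ be any knot whose Alexander polynomial is not divisible by $\Delta$. If $K_1\#\cdots\#K_r\#J$ is slice, then the $K_i$ can be grouped into pairs of the form $K,-K$.
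\end{theorem}

\begin{corollary}\label{basis}
The subgroup of $\calc$ generated by all admissible knots is a direct sum, with one $\zz$ for each pair $K\ne -K$ and one $\zz_2$ for each $K=-K$. In particular, concordant admissible knots are isotopic, and an admissible knot has finite order if and only if it is negative amphicheiral.
\end{corollary}

Thus the torsion conjecture holds in this subgroup, and Gordon's question has a positive answer there. We do not settle either question for all of $\calc$.

Behind these results is a rigidity theorem that compares an admissible knot with every knot concordant to it. Let $\vol(L)$ be the sum of the volumes of the hyperbolic pieces of the complement of $L$.

\begin{theorem}\label{minvol}
If $K$ is admissible and $L$ is any knot concordant to $K$, then $\vol(L)\ge\vol(K)$. If equality holds and $L$ is hyperbolic, then $L$ is isotopic to $K$.
\end{theorem}

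Since these theorems are proved in the topological category, they hold in the smooth category as well.

The proof has two parts. We first show that the commutator subgroup of $K$ embeds in a residually nilpotent group $\Gamma$ attached to the concordance, and that its cocycles with values in a skew field extend to $\Gamma$. For this we uniformize a space of Dirichlet functions to produce a 3--manifold, and then use the Thurston norm. We then regard the cocycles as functions on $\Gamma$. Multiplying these functions gives tree--like projections of $\Gamma$ to the cosets of the subgroup, and the projections extend the hyperbolic volume class over the concordance without increasing its norm.

Several ideas are borrowed. Gordon \cite{go} brought residual nilpotence into the study of concordance, and Cochran, Orr and Teichner \cite{cot} introduced skew field coefficients. The extension property for cocycles is the $L^2$--independence of \cite{aj}. Theorem \ref{klein} is a relative of the loop theorem for duality spaces \cite{cg}, and its proof adapts the classical uniformization of planar surfaces by the Dirichlet principle. Summing a cocycle over projections to cosets is the method of \cite{ho, fps}. The case of equality uses the smearing construction of Gromov and Thurston, in the form given in \cite{bbi}. For background on $L^2$--invariants see \cite{lu}.

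\section{Skew fields and volume classes}

Let $\Gamma$ be a nontrivial countable residually torsion--free nilpotent group. Such a group has a two--sided invariant order, and we fix one. Let $M=\qq((\Gamma))$ be the Malcev--Neumann skew field of series with well ordered support. For a subgroup $H$, let $\pr_H\colon M\to\qq((H))$ delete the terms outside $H$. This map is left $\qq((H))$--linear.

Let $\caln(\Gamma)\subset\ell^2(\Gamma)\subset\calu(\Gamma)$, where $\caln$ is the group von Neumann algebra and $\calu$ is its algebra of affiliated operators. Let $D=D(\Gamma)$ be the division closure of $\qq\Gamma$ in $\calu(\Gamma)$.

A skew field generated by a crossed product $k*G$ is {\it Hughes--free} if the following holds. Whenever a finitely generated subgroup of $G$ has the form $H\rtimes\langle g\rangle$ with $g$ of infinite order, the powers of $g$ are linearly independent over the skew field generated by $k*H$.

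\begin{theorem}[\cite{jl, hu}]\label{hughes}
Let $G$ be locally indicable. Then $D(G)$ is a skew field, and rank over $D(G)$ is von Neumann rank. For a field $k$, any two Hughes--free skew fields generated by a crossed product $k*G$ are isomorphic over $k*G$.
\end{theorem}

In algebras of affiliated operators, as in Malcev--Neumann series, coset representatives are linearly independent over the algebra of a subgroup. So the skew fields generated by $\qq\Gamma$ in $\calu(\Gamma)$ and in $M$ are both Hughes--free, and we regard $D$ as a subring of $M$. The next lemma passes information between the two descriptions of $D$.

\begin{lemma}\label{support}
Let $B$ be an $n\times d$ matrix over $D$ in which $d$ of the rows form an identity matrix. Suppose that the orthogonal projection onto the column span $B\,\calu(\Gamma)^d$ has entries in $\caln(H)$ for a subgroup $H$. Then the entries of $B$ lie in $\qq((H))$.
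\end{lemma}

\begin{proof}
Let $\Gamma^+=\zz[\Gamma/H]\rtimes\Gamma$, a locally indicable group. Write $s_{gH}$ for the generators of the abelian factor and set $s=s_H$. Then $s$ commutes with $\caln(H)$, so $sB=BC$ for a matrix $C$ over $\calu(\Gamma^+)$. The identity rows show that $C=s$. Thus $s$ commutes with the entries of $B$.

Let $k$ be the field of rational functions in the $s_{gH}$. Then $D(\Gamma^+)$ is a Hughes--free skew field generated by $k*\Gamma$, so it embeds in $k((\Gamma))$. There, $s$ commutes with $\sum a_gg$ only if $s_{gH}=s$ whenever $a_g\ne0$.
\end{proof}

Write $I_\Gamma$, or $I$, for the augmentation ideal of $\qq\Gamma$. A {\it unipotent module} is a nonzero finite dimensional $\qq\Gamma$--module annihilated by a power of $I$. The {\it normalized rank} of a matrix on such a module $R$ is its rank as a $\qq$--linear map, divided by $\dim R$.

\begin{lemma}\label{approx}
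Suppose that $H_1(\Gamma;\qq)$ is finite dimensional. Fix finitely many matrices over $\qq\Gamma$, a nonzero element $u$ of the $I$--adic completion of $\qq\Gamma$, and $\epsilon>0$. There is a unipotent module $R$ such that the normalized ranks of the matrices on $R$ and on $R^*$ are within $\epsilon$ of their ranks over $D$, and $u$ has normalized rank at least $1-\epsilon$ on $R$.
\end{lemma}

\begin{proof}
By the approximation theorem \cite{sc}, von Neumann rank over $\Gamma$ is the limit of the ranks over the maximal torsion--free nilpotent quotients of class $k$. Also, $u$ survives for large $k$. So we may assume that $\Gamma$ is nilpotent. Then $\qq\Gamma$ is an Ore domain with skew field of fractions $D$. By theorems of Jennings and Quillen \cite{pa}, $\bigcap I^m=0$, and $\bigoplus I^m/I^{m+1}$ is the enveloping algebra of a finite dimensional graded Lie algebra. It is therefore a domain with the Hilbert series of a weighted polynomial ring.

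Take $R=\qq\Gamma/I^m$. A nonzero element of the completion, of $I$--adic order $e$, acts on $R$ with kernel inside $I^{m-e}/I^m$. Its normalized rank thus tends to 1 as $m\to\infty$. Every matrix can be diagonalized by elementary operations and by multiplying rows and columns by nonzero elements, which proves the statements about $R$. For $R^*$, use the adjoint matrices.
\end{proof}

Let $V=D\otimes_{\qq\Gamma}I_\Gamma=H_1(\Gamma,1;D)$ and $dg=1\otimes(g-1)$. The derivations $c\colon\Gamma\to M$, that is, the maps with $c(gh)=c(g)+gc(h)$, correspond to the $D$--linear maps $V\to M$. We let $\Gamma$ act on $V$ by the affine action $v\mapsto gv+dg$. An element $g\ne1$ has exactly one fixed point, namely $(1-g)^{-1}dg$. Call a subgroup {\it null} if it fixes a point of $V$. Every class in $H^1(\Gamma;D)$ restricts to zero on a null subgroup.

We need two groups of results about 3--manifolds.

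\begin{theorem}[{\cite[Theorem 1.1]{he}}]\label{taut}
Let $(Y,R_+,R_-,\gamma)$ be a connected irreducible balanced sutured manifold with infinite fundamental group. Suppose that $\gamma$ and $R_\pm$ are incompressible and that $R_\pm$ minimize the Thurston norm in $H_2(Y,\gamma)$. Then the $L^2$--Betti numbers of $(Y,R_\pm)$ vanish.
\end{theorem}

Let $\Vol$ be the signed volume of a tetrahedron in $\hh^3\cup\partial\hh^3$. It is a cocycle, and its maximum $\nu$ is attained by a regular ideal tetrahedron. Let $E$ be a compact oriented 3--manifold whose boundary consists of tori. Since tori have amenable fundamental groups, a bounded class $\beta\in H^3_b(\pi_1E;{\bf R})$ has a unique relative lift. We write $\langle\beta,E\rangle$ for its value on the fundamental class.

\begin{theorem}\label{volume}
\begin{enumerate}
\item {\rm\cite{gr, bb}} The number $\langle\beta,E\rangle$ is additive under cutting along tori and vanishes on Seifert fibered pieces. For the exterior $E_L$ of a knot, $|\langle\beta,E_L\rangle|\le\|\beta\|\vol(L)/\nu$.
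\item {\rm\cite[Sections 2 and 3]{bbi}} Let $E$ be hyperbolic with group $\pi$. Let $u$ be a bounded measurable $\pi$--invariant cocycle on $(\hh^3)^4$ representing $\beta$. Then for almost every $\sigma\in(\hh^3)^4$,
$$\int_{\pi\backslash\Isom(\hh^3)}\pm u(g\sigma)\,dg=\frac{\langle\beta,E\rangle}{\vol(E)}\Vol(\sigma).$$
Here $dg$ is the invariant probability measure and the sign records the orientation behavior of $g$.
\item {\rm\cite[Theorem 1]{bbi}} Let $E$ be hyperbolic, and let $\beta$ be the pullback of the volume class by $\theta\colon\pi\to\Isom^+(\hh^3)$. If $\langle\beta,E\rangle=\vol(E)$, then $\theta$ is conjugate in $\Isom^+(\hh^3)$ to the holonomy of $E$.
\end{enumerate}
\end{theorem}

\section{Projections to cosets}

For a function $f$ on $\Gamma$ and $h\in\Gamma$, put
$$c_f(h)=\sum_{g\in\Gamma}\bigl(f(g^{-1}h)-f(g^{-1})\bigr)g.$$
Call $f\colon\Gamma\to\qq$ {\it tame} if every $c_f(h)$ has well ordered support. Then $c_f$ is a derivation into $M$. Every derivation $c$ arises in this way: let $f(h)$ be the coefficient of 1 in $c(h)$. The tame functions are invariant under left translation. Since the support of $c_{ff'}(h)$ lies in the union of the supports of $c_f(h)$ and $c_{f'}(h)$, they form an {\it algebra}.

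Let $Z_1,\dots,Z_r$ be subgroups of $\Gamma$, and call their left cosets {\it pieces}. We say that the family {\it splits} if for every tame $f$ and every piece $S$, some tame function agrees with $f$ on $S$ and is constant on each of the other pieces. By translation it is enough to check this for $S=Z_i$.

\begin{lemma}\label{proj}
If the family splits, there are $Z_i$--equivariant maps $p_i\colon\Gamma\to V$ with the following properties. Say that the piece $\gamma Z_i$ {\rm separates} $x$ and $y$ if $p_i(\gamma^{-1}x)\ne p_i(\gamma^{-1}y)$.
\begin{enumerate}
\item No piece separates two points of another piece.
\item Any three points are pairwise separated by at most one piece.
\end{enumerate}
In particular, $Z_i\cap\gamma Z_i\gamma^{-1}$ is null for $\gamma\notin Z_i$.
\end{lemma}

\begin{proof}
Choose elements $y_k\in\Gamma$ such that the $dy_k$ form a basis of $V$ modulo the span of all the $dZ_i$. Let $\cala$ be the algebra of tame functions with $f(gy_k)=f(g)$ for all $g$ and $k$. Every tame function agrees, up to a constant on each piece, with a function in $\cala$. A function in $\cala$ that is constant on each piece has zero derivation and so is constant.

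Let $\cala_S\subset\cala$ consist of the functions that are constant on each piece other than $S$. Write $x\sim_Sy$ if all of these functions agree at $x$ and $y$. Each piece other than $S$ lies in one class of $\sim_S$.

Let $S\ne S'$, $f\in\cala_S$ and $f'\in\cala_{S'}$. The product
$$\bigl(f-f(S')\bigr)\bigl(f'-f'(S)\bigr)$$
belongs to $\cala$, vanishes on $S$ and $S'$, and is constant on every other piece. Hence it is zero. It follows that every $x\in\Gamma$ satisfies $x\sim_SS'$ or $x\sim_{S'}S$. Among three points, two satisfy the same alternative. So three points cannot be pairwise inequivalent for both $S$ and $S'$.

It remains to construct a $Z_i$--equivariant map $\Gamma/{\sim_{Z_i}}\to V$. For this it suffices to show that the stabilizer $P\subset Z_i$ of the class of a point $x$ is null. Let $f\in\cala_{Z_i}$ and $p\in P$, $p\neq1$. Then $f(zpx)=f(zx)$ for all $z\in Z_i$, so
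$$0=\pr_{Z_i}\bigl(c_f(px)-c_f(x)\bigr)=\pr_{Z_i}c_f(p)-(1-p)\pr_{Z_i}c_f(x).$$
Thus $\pr_{Z_i}\bigl((1-p)^{-1}c_f(p)\bigr)$ is independent of $p$. This expression depends only on $f|_{Z_i}$ modulo constants. Since the family splits, the conclusion holds for every derivation $c$. Applying it to the derivations $c(\cdot)\gamma$, $\gamma\in\Gamma$, shows that $(1-p)^{-1}c(p)$ is independent of $p$. Hence so is $(1-p)^{-1}dp$, and $P$ is null.

Finally, $Z_i\cap\gamma Z_i\gamma^{-1}$ fixes the point $p_i(\gamma Z_i)$.
\end{proof}

\section{Lagrangians and Kleinian groups}

\begin{theorem}\label{klein}
Let $\Sigma$ be a closed connected oriented surface of genus $h\ge2$, with a homomorphism $\pi_1\Sigma\to\Gamma$. Suppose that $[\Sigma]$ vanishes in $H_2(\Gamma;\qq)$ and that $H_1(\Sigma;D)\to H_1(\Gamma;D)$ has rank at least $h-1$. Then $\Sigma$ is a boundary component of a compact oriented $3$--manifold $Y$ such that the homomorphism factors through an embedding $\pi_1Y\to\Gamma$, and the maps from $H_1(\Sigma;D)$ to $H_1(Y;D)$ and to $H_1(\Gamma;D)$ have the same kernel.
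\end{theorem}

Throughout this section we assume these hypotheses. The image $\Gamma_\Sigma$ of $\pi_1\Sigma$ is nontrivial, so $H^1(\Sigma;D)$ has dimension $2h-2$. It has a nonsingular cup product form, defined using the involution of $D$. Because $\Sigma$ bounds, the image of $H^1(\Gamma;D)$ is isotropic, and so it is a Lagrangian. Now replace $\Gamma$ by a finitely generated subgroup that contains $\Gamma_\Sigma$ and in which $\Sigma$ bounds. The image can only grow and it remains isotropic, so it is unchanged. We therefore assume that $\Gamma$ is finitely generated.

Give $\Sigma$ a hyperbolic metric and let $\widetilde\Sigma\to\Sigma$ be the covering with deck group $\Gamma$. Its components, which we call {\it leaves}, correspond to the cosets $\gamma\Gamma_\Sigma$. Choose a compactly supported smooth function $\rho$ on the base leaf whose translates sum to 1. A function $a\colon\Gamma\to\cc$ extends to the function $\tilde a(x)=\sum_ga(g)\rho(g^{-1}x)$ on $\widetilde\Sigma$. Let $\calf$ consist of the functions $\tilde a+b$, where $c_a$ takes values in $\ell^2(\Gamma)$ and $b\in C_c^\infty(\widetilde\Sigma)$. Let $\Lambda$ be the closure of $d\calf$ in the space $L^2$ of square integrable complex 1--forms.

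The space $\Lambda$ has two properties that we use. First,
\begin{equation}\label{lagr}
\int\alpha\wedge\alpha'=0\quad\text{for }\alpha,\alpha'\in\Lambda,\qquad\text{and}\qquad\Lambda^\perp=*\Lambda.
\end{equation}
Indeed, on $d\calf$ the integral is a cup product of $\ell^2$--valued cocycles of $\Gamma$, evaluated on $[\Sigma]$. As $\Lambda$ is closed under conjugation, $*\Lambda$ is orthogonal to $\Lambda$. Since $\Gamma$ is finitely generated, denominators can be cleared from any $\calu(\Gamma)$--valued derivation, so the harmonic part of $\Lambda$ has von Neumann dimension $h-1$. This is half the dimension of the space of harmonic forms, and the Hodge decomposition gives (\ref{lagr}).

Second,
\begin{equation}\label{chain}
d(\varphi\circ f)\in\Lambda\quad\text{for }f\in\calf\text{ and }\varphi\in C_c^\infty(\cc).
\end{equation}
To see this, write $f=\tilde a+b$. Since $\varphi$ is Lipschitz, $\widetilde{\varphi\circ a}\in\calf$. Off a compact set, the difference $\varphi\circ f-\widetilde{\varphi\circ a}$ and its derivative are bounded by a multiple of the local oscillation of $a$. The difference thus lies in the Sobolev space $W^{1,2}$, in which $C_c^\infty$ is dense.

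\begin{lemma}\label{cauchy}
Let $w$ be a holomorphic coordinate centered at $q\in\widetilde\Sigma$, and let $\chi$ be a cutoff function equal to $1$ near $q$. There is a unique meromorphic $1$--form $\eta_q$ with $\eta_q-d(\chi/w)\in\Lambda$. Up to a scalar it depends only on $q$.
\end{lemma}

\begin{proof}
For $\alpha\in\Lambda$ we have $\int\alpha\wedge\bar\alpha=0$, that is, $\|\alpha^{1,0}\|=\|\alpha^{0,1}\|$. So $\alpha\mapsto\alpha^{0,1}$ is injective on $\Lambda$ with closed range. A $(0,1)$--form orthogonal to $\Lambda$ lies in $*\Lambda$. Being an eigenvector of $*$, it also lies in $\Lambda$, and so it is zero. Hence there is a unique $\alpha\in\Lambda$ for which $d(\chi/w)+\alpha$ has type $(1,0)$ away from $q$. This form is closed, hence meromorphic. Changing $w$ or $\chi$ alters $\chi/w$ by a scalar factor and an element of $C_c^\infty$.
\end{proof}

Define a {\it chart} to be a union of leaves $\Omega$ together with a conformal embedding $z\colon\Omega\to S^2=\cc\cup\infty$, subject to two conditions. The image has full measure, and for every smooth $\varphi$ on $S^2$ the form $z^*d\varphi$, extended by zero, lies in $\Lambda$.

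\begin{lemma}\label{charts}
Every point of $\widetilde\Sigma$ lies in a chart. Two charts that meet have the same domain and differ by a M\"obius transformation. Multiplication by the characteristic function of a chart preserves $\Lambda$.
\end{lemma}

\begin{proof}
Write $\eta_q=d(\chi/w)+\lim df_k$ with $f_k\in\calf$. On each leaf, $f_k$ converges in $W^{1,2}_{\rm loc}$ modulo constants. Add constants so that $f_k$ converges on the leaf of $q$. After passing to a subsequence, on each leaf $f_k$ either converges almost everywhere or tends to $\infty$ almost everywhere. Let $\Omega_0$ be the union of the leaves of the first kind and let $f$ be the limit there. After a compactly supported change, $f_k=f$ near the support of $\chi$. The function $z=\chi/w+f$ is meromorphic on $\Omega_0$, with one simple pole.

Let $\varphi\in C_c^\infty(\cc)$. The function $\varphi\circ(\chi/w+f_k)$ differs from $\varphi\circ f_k$ by an element of $C_c^\infty$, so its differential lies in $\Lambda$ by (\ref{chain}). By dominated convergence these differentials converge in $L^2$ to $z^*d\varphi$ on $\Omega_0$ and to zero elsewhere. Thus $z^*d\varphi\in\Lambda$.

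Let $n(\zeta)$ be the number of preimages of $\zeta\in\cc$ under $z$. It is locally integrable, since $dz$ is square integrable away from $q$. By (\ref{lagr}),
$$\int_\cc n\,d\varphi\wedge d\psi=\int_{\Omega_0}z^*d\varphi\wedge z^*d\psi=0\qquad\text{for }\varphi,\psi\in C_c^\infty(\cc).$$
Taking $\psi$ linear on the support of $\varphi$ shows that $n$ is almost everywhere constant. A small disk about $q$ covers a neighborhood of $\infty$ once, and the rest of $\Omega_0$ has image of finite Euclidean area. So the constant is 1. Let $\Omega$ be the union of the leaves on which $z$ is nonconstant. There $z$ is open, and therefore injective. For smooth $\varphi$ on $S^2$, the form $d\varphi$ is an $L^2$ limit of differentials of functions in $C_c^\infty(\cc)$. Hence $(\Omega,z)$ is a chart.

A M\"obius image of a chart is a chart. If a chart $(\Omega,z)$ has its pole at $q$, then $(1-\chi)z$ is the pullback of a smooth function on $S^2$. So $dz$, extended by zero, is a multiple of $\eta_q$. This determines $\Omega$ from any one of its points. It also lets us normalize two charts $z,z'$ on $\Omega$ so that $z'=z+\kappa$ with $\kappa$ locally constant. We may assume further that $z(q')=z'(q')=0$ at some point $q'$. Then $dz/z^2$ and $dz'/z'^2$ are multiples of $\eta_{q'}$ that agree near $q'$, so they are equal. Hence $(z+\kappa)^2=z^2$ on every leaf of $\Omega$, and $\kappa=0$.

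Finally, let $\alpha\in\Lambda$. By (\ref{lagr}), the $L^2$ form $z_*(\alpha|_\Omega)$ on $S^2$ is weakly closed. It is therefore a limit of forms $d\varphi$, and so $\alpha|_\Omega\in\Lambda$.
\end{proof}

Let $(\Omega,z)$ be a chart containing the base leaf and let $Z'\subset\Gamma$ be the stabilizer of $\Omega$. The translates of $\Omega$ partition $\widetilde\Sigma$, so $\Omega/Z'=\Sigma$. The group $Z'$ acts on $S^2$ by M\"obius transformations, freely and properly discontinuously on $z(\Omega)$. It is thus a torsion--free Kleinian group, and
$$Y'=\bigl(\hh^3\cup z(\Omega)\bigr)/Z'$$
is an oriented 3--manifold with boundary $\Sigma$. It need not be compact, and we use Lemma \ref{proj} to control its homology.

\begin{lemma}\label{splits}
There is a subgroup $Z$ with $\Gamma_\Sigma\subset Z\subset Z'$ such that the family $\{Z\}$ splits.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_{2h}$ be standard generators of $\pi_1\Sigma$, and for a derivation $c$ of $\Gamma$ write $\vec c=(c(x_k))_k$. There is a matrix $B$ over $D$, in which $d$ rows form an identity matrix, such that the vectors $\vec c$ form $BM^d$ for $M$--valued derivations and $B\,\calu(\Gamma)^d$ for $\calu(\Gamma)$--valued ones.

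The corresponding closed subspace of $\ell^2(\Gamma)^{2h}$ consists of the cellular $\ell^2$--cocycles on $\widetilde\Sigma$ whose reduced classes are represented by forms in $\Lambda$. By Lemma \ref{charts} it is preserved by restriction of support to $Z'$. So the projection onto it has entries in $\caln(Z')$. By Lemma \ref{support}, the entries of $B$ are supported in $Z'$. Let $Z$ be generated by $\Gamma_\Sigma$ and these supports. Then $\pr_Z$ preserves $BM^d$.

We claim that a tame function $f$ that is constant on each coset $g\Gamma_\Sigma\subset Z$ is constant on $Z$. Let $b$ be a column of $B$, and choose a tame $u$ with $\vec c_u=b$. The vector $b'=\pr_Z\vec c_{fu}$ lies in $BM^d$, and it is obtained from $b$ by multiplying the coefficient of each $g$ by $f(g^{-1})$. The identity rows show that $b'=f(1)b$. So $f(g^{-1})=f(1)$ for all $g$ in the support of $b$. Applying this to the translates of $f$ by $Z$ shows that $f|_Z$ is invariant under right multiplication by a generating set of $Z$. This proves the claim. By translation, the claim holds on every coset of $Z$.

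Given any tame $f$, choose a tame $f'$ with $\vec c_{f'}=\pr_Z\vec c_f$. By the claim, $f'$ is constant on each coset of $Z$ other than $Z$, and $f-f'$ is constant on $Z$.
\end{proof}

\begin{proof}[{\bf COMPLETION OF PROOF, THEOREM \ref{klein}}]
Let $p\colon\Gamma\to V$ be given by Lemmas \ref{splits} and \ref{proj}. Let $C_*$ be the complex of rational alternating chains on the set $V$. For $k\ge2$, map homogeneous $k$--chains of $\Gamma$, modulo $\Gamma$, to the coinvariants $(C_k)_Z$ by
$$(g_0,\dots,g_k)\longmapsto\sum_{\gamma Z}\,[\,p(\gamma^{-1}g_0),\dots,p(\gamma^{-1}g_k)\,].$$
By Lemma \ref{proj}(2) at most one term is nonzero, so the map is defined and commutes with the boundary from degree 3 to degree 2. Represent $[\Sigma]$ by a cycle with vertices in $\Gamma_\Sigma$. By Lemma \ref{proj}(1), only the coset $Z$ contributes to its image. Since $\Sigma$ bounds in $\Gamma$, we conclude that $[\Sigma]$ is in the kernel of $p_*\colon H_2(Z;\qq)\to H_2((C_*)_Z)$.

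The group $Z$ is torsion--free and no nontrivial element fixes two points of $V$. Hence $C_{*\ge1}$ is a free resolution of the kernel of the augmentation $C_0\to\qq$, and $p_*$ is the connecting homomorphism of the resulting short exact sequence. So $[\Sigma]$ comes from $H_2(Z;C_0)$. By Shapiro's lemma, it is a sum of classes carried by null subgroups. This relation already holds in some finitely generated $Z_0$ with $\Gamma_\Sigma\subset Z_0\subset Z$.

Classes in $H^1(\Gamma;D)$ vanish on null subgroups. Therefore their cup products with classes in $H^1(Z_0;D)$ vanish on $[\Sigma]$. The image of $H^1(Z_0;D)$ in $H^1(\Sigma;D)$ is thus orthogonal to the Lagrangian image of $H^1(\Gamma;D)$, which it contains. The two images are equal, and dually so are the two kernels in $H_1(\Sigma;D)$.

The cover of $Y'$ with group $Z_0$ has $\Sigma$ as a boundary component. By the relative core theorem \cite{mc}, it has a compact core $Y$ containing $\Sigma$.
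\end{proof}

\section{Proof of Theorems \ref{main} and \ref{minvol}}

\noindent{\bf NOTATION:}\\
Let $K=K_1\#\cdots\#K_r$, where the $K_i$ are admissible with the same Alexander polynomial $\Delta$. Let $W$ be the exterior of a concordance from $K$ to an arbitrary knot $L$; tubular neighborhoods exist by \cite{fq}. Let $\widetilde W$ be its infinite cyclic cover, with deck transformation $t$. Write $A(K)$ for the rational Alexander module. Until the completion of the proof we assume that
\begin{equation}\label{inj}
A(K)\to H_1(\widetilde W;\qq)\ \text{ is injective.}
\end{equation}
Let $\Gamma$ be the largest residually torsion--free nilpotent quotient of $\pi_1\widetilde W$. The corresponding quotient of $\pi_1W$ is $\hat\Gamma=\Gamma\rtimes\langle\mu\rangle$, where $\mu$ is a meridian. The group of $K_i$ is $\Pi_i=G_i\rtimes\langle\mu\rangle$, where $G_i$ is the commutator subgroup. Let $F_i$ be a minimal genus Seifert surface for $K_i$. Let $F$ be their boundary connected sum, with genus $g$ and boundary $\lambda$.
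\vskip.1in

Since $W$ is a homology circle, $t-1$ acts surjectively on the finitely generated $\zz[t^{\pm1}]$--module $H_k(\widetilde W;\zz)$ for $k>0$. By Nakayama's lemma this module is annihilated by a polynomial $f$ with $f(1)=1$. In particular $H_*(\widetilde W;\qq)$ is finite dimensional. The next lemma is the only place where nonresonance is used.

\begin{lemma}\label{genus}
In $\Gamma$, the element $\lambda$ is not a product of fewer than $g$ commutators.
\end{lemma}

\begin{proof}
Let $H=H_1(\widetilde W;\qq)$. The second lower central quotient of $\Gamma$, tensored with $\qq$, is $\wedge^2H$ modulo the image of $H_2(\widetilde W;\qq)$. Let $H_\Delta$ be the $\Delta$--primary summand of $H$. Since $\Delta$ is symmetric, every eigenvalue of $t$ on $\wedge^2H_\Delta$ is either 1 or a quotient of distinct roots of $\Delta$. None of these is an eigenvalue on $H_2(\widetilde W;\qq)$. So $H_2(\widetilde W;\qq)$ maps to zero in $\wedge^2H_\Delta$, and $\lambda$ has a well defined class there.

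The surface $F$ shows that this class is $\sum_{k=1}^ga_k\wedge b_k$, where the $a_k,b_k$ form a basis of $H_1(F;\qq)=A(K)$. By (\ref{inj}) it has rank $2g$. A product of $g'$ commutators has a class of rank at most $2g'$.
\end{proof}

\begin{lemma}\label{indep}
If $x_1,\dots,x_{2g}$ is a basis of $\pi_1F$, then $dx_1,\dots,dx_{2g}$ are linearly independent in $V$.
\end{lemma}

\begin{proof}
The statement is equivalent to the injectivity of $H_1(F;D)\to H_1(\Gamma;D)$.

The double of $W$ along the exterior of $L$ is the exterior of a concordance from $K$ to itself, and it retracts onto $W$. So it satisfies (\ref{inj}), and the group associated with it contains $\Gamma$. A linear relation among the $dx_k$ would persist in this larger group. We may therefore assume that $L=K$.

Let $\Sigma\subset\partial\widetilde W$ be the union of the two copies of $F$, a surface of genus $h=2g$. Since $\deg\Delta_K=2g$, the inclusion $\Sigma\to\partial\widetilde W$ is a rational homology equivalence. The class $[\Sigma]$ is fixed by $t$, so it vanishes in $H_2(\widetilde W;\qq)$.

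We next check the rank hypothesis of Theorem \ref{klein}. By Milnor duality \cite{mil}, the pair $(\widetilde W,\partial\widetilde W)$ satisfies 3--dimensional Poincar\'e duality over $\qq$. By the five lemma, both this duality and the homology equivalence hold with coefficients in any unipotent $\Gamma$--module $R$. Hence the images of $H^1(\widetilde W;R)$ and $H^1(\widetilde W;R^*)$ in the cohomology of $\Sigma$ are each other's annihilators. Their dimensions add up to $\dim H^1(\Sigma;R)\ge(2h-2)\dim R$. Moreover $H^1(\widetilde W;R)=H^1(\Gamma;R)$, since a cocycle defines a unipotent affine action.

Factor $\pi_1\Sigma\to\Gamma$ through a finitely presented group $\Gamma_0$ that gives the same kernel on $H_1(\Sigma;D)$. The inequality on dimensions remains true for the images of $H^1(\Gamma_0;R)$ and $H^1(\Gamma_0;R^*)$. These dimensions are computed from the ranks of finitely many matrices over $\qq\Gamma$. By Lemma \ref{approx}, the map $H_1(\Sigma;D)\to H_1(\Gamma;D)$ has rank at least $h-1$.

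Let $Y$ be given by Theorem \ref{klein}. It suffices to show that $H_1(F;D)\to H_1(Y;D)$ is injective. Double $Y$ along the complement in $\partial Y$ of a neighborhood of $F$. The result $Y_1$ retracts onto $Y$, and its boundary consists of two copies of $F$ and an annulus $\gamma$ with core $\lambda$. Let $Y_2$ be the prime summand of $Y_1$ containing the boundary. It is an irreducible balanced sutured manifold whose fundamental group maps to $\Gamma$.

By Lemma \ref{genus}, a connected oriented surface in $Y_2$ with boundary $\lambda$ has genus at least $g$. In particular $\gamma$ and both copies of $F$ are incompressible. Given any surface representing $[F]\in H_2(Y_2,\gamma)$, we can cap its inessential boundary circles with disks and join oppositely oriented ones by annuli. This does not increase its Thurston complexity, and leaves the single boundary circle $\lambda$. So both copies of $F$ minimize the norm.

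By Theorem \ref{taut}, the inclusion of $F$ in $Y_2$ is injective on first $L^2$--homology. The same is true for $Y_1$, since $\pi_1Y_2$ is a free factor of $\pi_1Y_1$. It is then true for $Y$, since $\pi_1Y$ is a subgroup of $\pi_1Y_1$ containing $\pi_1F$. As $\pi_1Y$ embeds in $\Gamma$, this is the required injectivity over $D$.
\end{proof}

\begin{lemma}\label{embed}
Each $G_i$ embeds in $\Gamma$. Any choice of derivations $G_i\to M$, one for each $i$, extends to a single derivation of $\Gamma$. The family $G_1,\dots,G_r$ splits.
\end{lemma}

\begin{proof}
Let $X_n$ be the part of the infinite cyclic cover of the exterior of $K_i$ between $t^{-n}F_i$ and $t^nF_i$. Then $G_i$ is the increasing union of the $\pi_1X_n$. The Seifert matrix is nonsingular, so $H_*(X_n,F_i;\qq)=0$. The pair is then acyclic with unipotent coefficients, and so by Lemma \ref{approx} with coefficients in $D$. Thus derivations $G_i\to M$ correspond bijectively to derivations $\pi_1F_i\to M$. The extension statement now follows from Lemma \ref{indep}.

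Let $\bar G$ be the image of $G_i$ in $\Gamma$, and suppose that $G_i\to\bar G$ is not injective. Let $x_1,\dots,x_m$ be a basis of $\pi_1F_i$. By the rational form of Stallings' theorem \cite{st}, the completed group algebras of $\pi_1F_i$, $\pi_1X_n$ and $G_i$ all equal the algebra of noncommutative power series in the $x_k-1$. Since $G_i$ is residually torsion--free nilpotent, there is a largest $e\ge1$ such that the kernel of $\qq G_i\to\qq\bar G$ lies in $I^e$. Choose $a\notin I^{e+1}$ in this kernel, and write $a=\sum u_k(x_k-1)$ in the completion. Some $u_k$ has order $e-1$. Since $\qq G_i/I^e=\qq\bar G/I^e$, this $u_k$ has nonzero image $u$ in the completion of $\qq\bar G$.

Choose $n$ with $a\in\qq[\pi_1X_n]$. By killing finitely many elements of the kernel of $\pi_1X_n\to\bar G$, form a finitely presented group $G_0$ in whose group ring $a$ vanishes. A derivation $c$ from $G_0$ to a unipotent $\bar G$--module is determined by the $c(x_k)$, and it satisfies $\sum u_kc(x_k)=0$. Lemma \ref{approx}, applied to $\bar G$, the Fox matrix of $G_0$, and $u$, gives $\dim_D D\otimes_{\qq G_0} I_{G_0}\le m-1$. This contradicts Lemma \ref{indep}.

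Finally, let $f$ be tame. Extend to $\Gamma$ the derivations given by $\pr_{G_i}c_f$ on $G_i$ and by zero on the other $G_j$. Up to a constant, the corresponding tame function agrees with $f$ on $G_i$, and it is constant on every other piece.
\end{proof}

\begin{lemma}\label{abelian}
A null subgroup of $G_i$ is abelian.
\end{lemma}

\begin{proof}
Suppose that $a,b\in G_i$ do not commute and that $P=\langle a,b\rangle$ is null. By Lemma \ref{embed}, $D\otimes I_{G_i}$ injects in $V$. So the equation $(1-a)^{-1}da=(1-b)^{-1}db$ holds in $D(H)\otimes I_H$, where $H=\pi_1X_n$ and $n$ is large. Every derivation $c\colon H\to\ell^2(H)$ then has the form $c(p)=(1-p)\xi$ on $P$, with $\xi\in\calu(H)$. The group $P$ is a nonelementary Kleinian group, so it is not amenable, and $(1-a)^*(1-a)+(1-b)^*(1-b)$ has a bounded inverse. Hence $\xi\in\ell^2(H)$. Consequently, any function $f$ on $H$ for which $c_f$ is $\ell^2$--valued has a limit at infinity along $P$.

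The manifold $X_n$ is irreducible and atoroidal, with boundary of genus at least two. By Thurston's hyperbolization theorem, $H$ is a convex cocompact Kleinian group with nonempty domain of discontinuity. For $w$ in this domain, the spherical derivatives satisfy $\sum_{h\in H}|h'(w)|^2<\infty$. So for smooth $\varphi$ on $S^2$, the function $f(h)=\varphi(hw)$ has $\ell^2$--valued $c_f$. If $\varphi$ distinguishes the attracting fixed points of $a$ and $b$, then $f(a^k)$ and $f(b^k)$ have different limits. This is a contradiction.
\end{proof}

\begin{theorem}\label{rigid}
Under assumption {\rm(\ref{inj})}, $\vol(K)\le\vol(L)$. Suppose that equality holds and that $L$ is a connected sum of hyperbolic knots $L_j$. Then $L$ has $r$ summands, and after reordering $L_i$ is isotopic to $K_i$. Furthermore, $A(L_i)$ and $A(K_i)$ have the same image in $H_1(\widetilde W;\qq)$.
\end{theorem}

\begin{proof}
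{\it The inequality.} Let $\Pi_i$ act on $\hh^3$ by its holonomy. Abelian subgroups have fixed points in $\partial\hh^3$, so by Lemma \ref{abelian} there is a $G_i$--equivariant map $V\to\partial\hh^3$. Composing with the map $p_i$ of Lemma \ref{proj} gives $q_i\colon\Gamma\to\partial\hh^3$. For ${\bf x}=(x_0,\dots,x_3)\in\Gamma^4$ put
$$v_i({\bf x})=\sum_{\gamma G_i}\Vol\bigl(q_i(\gamma^{-1}x_0),\dots,q_i(\gamma^{-1}x_3)\bigr),\qquad v=\sum_iv_i.$$
A piece contributes only if it pairwise separates the four points. So at most one piece contributes to $v({\bf x})$. Hence the $v_i$ and $v$ are $\Gamma$--invariant cocycles bounded by $\nu$.

The group $\hat\Gamma$ acts on the set $\Gamma=\hat\Gamma/\langle\mu\rangle$. Let $\LIM$ be an invariant mean on $\zz$, and set $\bar v_i({\bf x})=\LIM_nv_i(\mu^n{\bf x})$. These cocycles and their sum $\bar v$ are $\hat\Gamma$--invariant. They define classes $\beta_i$ and $\beta=\sum\beta_i$ in $H^3_b(\hat\Gamma;{\bf R})$, with $\|\beta\|\le\nu$.

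We compute the restriction of $\beta_i$ to $\Pi_j$ on the orbit $G_j\subset\Gamma$. For $j\ne i$ it is zero, by Lemma \ref{proj}(1). On $G_i$ we have $v_i=\Vol\circ q_i$. Let $q_i'\colon G_i=\Pi_i/\langle\mu\rangle\to\partial\hh^3$ be the $\Pi_i$--equivariant map sending 1 to the fixed point of $\mu$. The prism construction writes $\Vol\circ q_i-\Vol\circ q_i'$ as the coboundary of a bounded $G_i$--invariant cochain. Averaging this cochain over $\mu$ shows that $\beta_i$ restricts to the volume class of $\Pi_i$.

The fundamental class of $\partial W$ vanishes in $W$. By Theorem \ref{volume}(1),
\begin{equation}\label{degree}
\langle\beta_i,E_L\rangle=\langle\beta_i,E_K\rangle=\vol(K_i).
\end{equation}
Summing over $i$ gives $\vol(K)=\langle\beta,E_L\rangle\le\vol(L)$.

\vskip.05in
{\it Equality: large triangles determine the same piece.} Under the further hypotheses, $\langle\beta,E_{L_j}\rangle=\vol(L_j)$ for every $j$. Fix $j$, let $\pi$ be the group of $L_j$, and let $\theta\colon\pi\to\hat\Gamma$ be the natural map. Choose a $\theta$--equivariant map $s\colon\hh^3\to\Gamma$ that is constant on a polyhedral fundamental domain.

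For a triple $\tau$ in $\hh^3$, let $S_n(\tau)$ be the piece that pairwise separates the three points $\mu^ns(\tau)$, if there is one. Let $e_n(\tau,\tau')$ be 0 if $S_n(\tau)$ and $S_n(\tau')$ are defined and equal, and 1 otherwise. The function $e=\LIM_ne_n$ is $\pi$--invariant and satisfies the triangle inequality. Put
$$\delta(\tau,\tau')=\int_{\pi\backslash\Isom(\hh^3)}e(g\tau,g\tau')\,dg.$$
If $\tau$ and $\tau'$ are faces of a tetrahedron $\sigma$, then $|\bar v(s(\sigma))|\le\nu(1-e(\tau,\tau'))$. Apply Theorem \ref{volume}(2) to $u=\bar v\circ s$. Both sides of that formula are continuous in $\sigma$, the left side by dominated convergence, so it holds for every $\sigma$. We obtain
\begin{equation}\label{faces}
\delta(\tau,\tau')\le1-|\Vol(\sigma)|/\nu.
\end{equation}

We claim that $\delta(\tau_k,\tau_k')\to0$ whenever $\tau_k$ and $\tau'_k$ each converge to a triple of distinct ideal points. By the triangle inequality we may change one vertex at a time. So assume that $\tau_k$ and $\tau_k'$ share two vertices, and that the limits are $(a,b,c)$ and $(a,b,c')$. Join $c$ to $c'$ by a smooth path missing $a$ and $b$, and divide it into $m$ equal steps $c_0,\dots,c_m$. Choose $y_l$ so that $(a,b,c_l,y_l)$ is regular. Volume is a smooth function of the cross ratio near its maximum, so
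$$|\Vol(a,b,c_{l+1},y_l)|\ge\nu(1-C/m^2),$$
with $C$ independent of $l$ and $m$. Approximate these ideal points by points of $\hh^3$, and pass from $(a,b,c_l)$ to $(a,b,y_l)$ to $(a,b,c_{l+1})$ using (\ref{faces}). Summing over $l$ gives $\limsup\delta(\tau_k,\tau'_k)\le C/m$. Since $m$ is arbitrary, the claim follows.

\vskip.05in
{\it Equality: the homomorphism.} Fix a sequence $\tau_k$ as in the claim. Then $\delta(\tau_k,h\tau_k)\to0$ for every isometry $h$. For compact $Q\subset\Isom(\hh^3)$, dominated convergence gives
$$\int_Q\int_Qe(g\tau_k,g'\tau_k)\,dg\,dg'\le C_Q\int_{Q^{-1}Q}\delta(\tau_k,h\tau_k)\,dh\longrightarrow0.$$
Let $h_0=1,h_1,\dots,h_m$ lie in the commutator subgroup $\pi'$. Take $Q=\bigcup h_lQ_0$, with $Q_0$ compact of positive measure. We find $k$ and $g,g'\in Q_0$ with $\sum_le(h_lg\tau_k,g'\tau_k)<1$. Hence for some $n$ the pieces
$$S_n(h_lg\tau_k)=\mu^n\theta(h_l)\mu^{-n}\,S_n(g\tau_k)$$
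are all defined and equal. It follows that the image of every finitely generated subgroup of $\pi'$ is conjugate in $\hat\Gamma$ into some $G_i$.

The group $\theta(\pi')$ is not abelian, since otherwise $\theta(\pi)$ would be amenable and $\theta^*\beta$ would vanish. Let $\mu'\in\pi$ be a meridian. Choose a finitely generated $U\subset\pi'$ with $\theta(U)$ nonabelian and $\pi=\langle U,\mu'\rangle$. After conjugating $\theta$, both $\theta(U)$ and $\theta(\mu'U\mu'^{-1})$ lie in one $G_i$. Write $\theta(\mu')=\gamma\mu$ with $\gamma\in\Gamma$. Then $G_i\cap\gamma G_i\gamma^{-1}$ is nonabelian, so $\gamma\in G_i$ by Lemmas \ref{proj} and \ref{abelian}. Therefore $\theta(\pi)\subset\Pi_i$.

Now $\theta^*\beta=\theta^*\beta_i$ is the pullback of the volume class, and the other summands of $\beta$ pull back to zero. By Theorem \ref{volume}(3), $\theta$ is induced by an orientation preserving finite covering from the complement of $L_j$ to that of $K_i$. By (\ref{degree}), the volumes of the $L_j$ assigned in this way to a given $K_i$ add up to $\vol(K_i)$. So there is exactly one of them, and its covering is a homeomorphism. It respects the generators of first homology, so by the Gordon--Luecke theorem \cite{gl} the oriented knots $L_j$ and $K_i$ are isotopic. Conjugation in $\hat\Gamma$ acts on $H_1(\Gamma;\qq)=H_1(\widetilde W;\qq)$ by powers of $t$, which gives the last statement.
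\end{proof}

\begin{proof}[{\bf COMPLETION OF PROOF, THEOREMS \ref{main} AND \ref{minvol}}]
The exterior $W$ of a concordance from $K$ to $L$ is also the exterior of a slice disk for $K\#-L$, and conversely. The kernel $P$ of $A(K\#-L)\to H_1(\widetilde W;\qq)$ satisfies $P=P^\perp$ for the nonsingular rational Blanchfield form.

If $K$ is admissible, then $A(K)$ is a simple module and is not isotropic. So $A(K)\cap P=0$, which is (\ref{inj}). Theorem \ref{minvol} now follows from Theorem \ref{rigid}.

We prove Theorem \ref{main} first when $J$ is trivial. Let $A=\bigoplus A(K_i)$, an orthogonal sum of simple modules, and write $A_T$ for the sum over a set $T$ of indices. Choose $T$ maximal with $A_T\cap P=0$. By simplicity $A_T+P=A$. Taking orthogonal complements gives $A_{T'}\cap P=0$, where $T'$ is the complement of $T$. So the slice disk gives a concordance between $\#_{i\in T}K_i$ and $\#_{j\in T'}(-K_j)$ that satisfies (\ref{inj}) at both ends. Applying Theorem \ref{rigid} in both directions shows that the volumes are equal. The summands therefore fall into pairs with $K_j=-K_i$. Moreover, the Alexander modules of the two members of a pair have the same nonzero image in $H_1(\widetilde W;\qq)$.

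In general, let $K=K_1\#\cdots\#K_r$ and let $W$ be the exterior of a concordance from $K$ to $-J$. Its double $W'$ along the exterior of $-J$ is the exterior of a slice disk for $K\#-K$. By the case just proved, the $2r$ summands of $K\#-K$ fall into pairs as above. Since $\Delta$ does not divide $\Delta_J$, the Mayer--Vietoris sequence shows that the $\Delta$--primary part of $H_1(\widetilde W';\qq)$ is the direct sum of those of the two halves. The members of a pair have the same nonzero image, so they lie in the same half. Hence $K_1,\dots,K_r$ are paired among themselves.
\end{proof}

\begin{proof}[Proof of Corollary \ref{basis}]
If $K$ is admissible, so is $-K$. Suppose that a connected sum of admissible knots is slice. For each polynomial $\Delta$ that occurs, apply Theorem \ref{main} with $J$ the sum of the summands having other polynomials. Thus every relation is a sum of relations $K\#-K=0$.
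\end{proof}

\section{Applications}\label{apps}

Nonresonance can be decided by factoring the polynomial whose roots are the quotients of the roots of $\Delta$. The following tests are quicker. We regard the Conway polynomial as a polynomial in $z^2=t-2+t^{-1}$.

\begin{lemma}\label{tests}
An Alexander polynomial $\Delta$ of degree $2g>0$ is nonresonant in each of the following cases.
\begin{enumerate}
\item $\Delta$ is a multiple of $(t+1)^{2g}$ modulo some prime. This always holds if $g=1$.
\item The Galois group of $\Delta$ contains all permutations of the roots that commute with inversion, $|\Delta(-1)|>1$, and some prime divides the discriminant of the Conway polynomial but not its leading coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
An algebraic number congruent to 1 modulo some prime ideal is not a root of any $f\in\zz[t]$ with $f(1)=1$, and neither are its conjugates.

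In case (1) all roots are congruent to $-1$. A quadratic Alexander polynomial has the form $kt^2-(2k+1)t+k$ with $k\ne0$, and this is $k(t+1)^2$ modulo any prime factor of $4k+1$.

In case (2) the ordered pairs of distinct roots form two Galois orbits, the inverse pairs and the others. Modulo a prime dividing $\Delta(-1)$, some root $\alpha$ is congruent to $-1$, so $\alpha/\alpha^{-1}\equiv1$. Modulo the prime dividing the discriminant, all roots are units, and $\alpha+\alpha^{-1}\equiv\alpha'+\alpha'^{-1}$ for some $\alpha'\ne\alpha^{\pm1}$. Then $\alpha\equiv\alpha'^{\pm1}$, which handles the second orbit.
\end{proof}

\begin{corollary}\label{alt}
Let $K$ be an alternating knot, not a torus knot, whose Alexander polynomial is irreducible and nonresonant. Suppose that $K$ is two--bridge, or that the leading coefficient of $\Delta_K$ is a prime power. Then $K$ is admissible. If $K$ is not negative amphicheiral, then $K\#J$ has infinite order in $\calc$ for every knot $J$ whose Alexander polynomial is not divisible by $\Delta_K$.
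\end{corollary}

\begin{proof}
By the theorem of Crowell and Murasugi, the degree of $\Delta_K$ is twice the genus. Irreducibility then implies that $K$ is prime, so it is hyperbolic \cite{me}. The commutator subgroup is residually torsion--free nilpotent by \cite{jo} in the first case and by \cite{mm} in the second; see the introduction of \cite{jo}. The last statement is Theorem \ref{main} applied to multiples of $K\#J$.
\end{proof}

\noindent{\bf Genus One Knots.} A quadratic Alexander polynomial is irreducible exactly when the knot is not algebraically slice. So, with the exception of the trefoils, every genus one two--bridge knot that is not algebraically slice is admissible. This includes the $k$--twisted doubles of the unknot with $k>0$ and $4k+1$ not a square. Each of these knots is the unique hyperbolic knot of least volume in its topological concordance class.

\vskip.1in
\noindent{\bf Reverses.} The reverse of an admissible knot is admissible. Corollary \ref{basis} thus gives the following.

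\begin{corollary}
An admissible knot is concordant to its reverse if and only if it is invertible.
\end{corollary}

For example, the pretzel knot $P(3,7,15)$ is alternating and noninvertible \cite{tr}, with Alexander polynomial $43t^2-85t+43$. It has nonzero signature, so neither it nor its reverse is its concordance inverse. Hence the knot and its reverse are linearly independent in $\calc$.

Finally, Livingston and Naik \cite{ln3} raised the problem of ruling out torsion after an algebraically slice knot $J$ has been added. For an admissible knot $K\ne-K$, Theorem \ref{main} does this for every $J$, algebraically slice or not, provided that $\Delta_K$ does not divide $\Delta_J$. No condition is placed on the homology of the branched covers of either knot.

\begin{thebibliography}{99}

\bibitem{ar} I.~Agol and Q.~Ren, {\it Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

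\bibitem{aj} Y.~Antol\'{\i}n and A.~Jaikin-Zapirain, {\it The Hanna Neumann conjecture for surface groups}, Compos. Math. 158 (2022).

\bibitem{bb} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini and M.~B.~Pozzetti, {\it Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014).

\bibitem{bbi} M.~Bucher, M.~Burger and A.~Iozzi, {\it A dual interpretation of the Gromov--Thurston proof of Mostow rigidity and volume rigidity for representations of hyperbolic lattices}, in Trends in Harmonic Analysis, Springer, 2013; arXiv:1205.1018.

\bibitem{cg} A.~Casson and C.~Gordon, {\it A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983).

\bibitem{cot} T.~Cochran, K.~Orr and P.~Teichner, {\it Knot concordance, Whitney towers and $L^2$--signatures}, Ann. of Math. 157 (2003).

\bibitem{fq} M.~Freedman and F.~Quinn, {\it Topology of 4--Manifolds}, Princeton University Press, 1990.

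\bibitem{fps} R.~Frigerio, M.~B.~Pozzetti and A.~Sisto, {\it Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015).

\bibitem{go} C.~Gordon, {\it Ribbon concordance of knots in the 3--sphere}, Math. Ann. 257 (1981).

\bibitem{gl} C.~Gordon and J.~Luecke, {\it Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989).

\bibitem{gr} M.~Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{he} G.~Herrmann, {\it Sutured manifolds and $\ell^2$--Betti numbers}, arXiv:1804.09519.

\bibitem{hu} I.~Hughes, {\it Division rings of fractions for group rings}, Comm. Pure Appl. Math. 23 (1970).

\bibitem{ho} M.~Hull and D.~Osin, {\it Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

\bibitem{jl} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, {\it The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

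\bibitem{jo} J.~Johnson, {\it Residual torsion-free nilpotence, bi-orderability and two-bridge links}, arXiv:1912.08947.

\bibitem{kim} S.-G.~Kim, {\it Polynomial splittings of Casson--Gordon invariants}, Math. Proc. Cambridge Philos. Soc. 138 (2005).

\bibitem{k} R.~Kirby, {\it Problems in low-dimensional topology}, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem{le} J.~Levine, {\it Invariants of knot cobordism}, Invent. Math. 8 (1969).

\bibitem{lisca} P.~Lisca, {\it Sums of lens spaces bounding rational balls}, Algebr. Geom. Topol. 7 (2007).

\bibitem{ln2} C.~Livingston and S.~Naik, {\it Knot concordance and torsion}, Asian J. Math. 5 (2001).

\bibitem{ln3} C.~Livingston and S.~Naik, {\it Stabilizing four-torsion in classical knot concordance}, arXiv:0908.0005.

\bibitem{lu} W.~L\"uck, {\it $L^2$--Invariants: Theory and Applications to Geometry and $K$--Theory}, Springer, 2002.

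\bibitem{mm} E.~Mayland and K.~Murasugi, {\it On a structural property of the groups of alternating links}, Canad. J. Math. 28 (1976).

\bibitem{mc} D.~McCullough, {\it Compact submanifolds of 3--manifolds with boundary}, Quart. J. Math. Oxford 37 (1986).

\bibitem{me} W.~Menasco, {\it Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).

\bibitem{mil} J.~Milnor, {\it Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem{mi} K.~Miyazaki, {\it Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem{pa} I.~B.~S.~Passi, {\it Group Rings and Their Augmentation Ideals}, Lecture Notes in Math. 715, Springer, 1979.

\bibitem{sc} T.~Schick, {\it $L^2$--determinant class and approximation of $L^2$--Betti numbers}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{st} J.~Stallings, {\it Homology and central series of groups}, J. Algebra 2 (1965).

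\bibitem{tr} H.~Trotter, {\it Non-invertible knots exist}, Topology 2 (1963).

\end{thebibliography}

\end{document}
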